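\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{constr}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\mr}{\mathrm}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\Hdg}{{\mathrm H}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\sing}{{\mathrm{sing}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\scn}{{\mathrm{sc}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
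\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\title[Quillen's theorem for Hodge cohomology]{Quillen's theorem for the Hodge and de Rham cohomology of classifying stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group in characteristic $p>0$. We prove the analogue of Quillen's theorem for the Hodge and de Rham cohomology rings of $BG$: nilpotence is detected on the subgroups $\mu_p^a\times(\Z/p)^b$, and the minimal primes and the Krull dimension can be read off from the root datum. There is no restriction on $G$ or $p$. For odd $p$ we deduce that both rings are $F$-isomorphic to the associated graded ring of the mod $p$ singular cohomology of $BG(\C)$ for a natural filtration. For $p=2$ even the Krull dimensions can differ, for instance for the simply connected group $E_7$.
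\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a split connected reductive group $G$ over $\Z$. When $p$ is a torsion prime for $G$, the ring $H^*_\sing(BG(\C);\F_p)$ is hard to compute. Its structure modulo nilpotents is nevertheless known in complete generality. By Quillen's theorem \cite{Q1}, nilpotence is detected on elementary abelian $p$-subgroups, the minimal primes correspond to the conjugacy classes of the maximal such subgroups, and the Krull dimension is the $p$-rank $\rk_pG(\C)$.

Totaro \cite{Tot} asked how this ring is related to the Hodge and de Rham cohomology rings $H^*_\Hdg(BG/\F_p)$ and $H^*_\dR(BG/\F_p)$ of the classifying stack. He showed that the three rings agree at non-torsion primes, and for $\mr{SO}_n$ at $p=2$, but that they differ for $\mr{Spin}_{11}$. Further computations at $p=2$ were made by Primozic \cite{Pri} for $G_2$ and $\mr{Spin}_n$ with $n\le 11$, and by Kubrak and Scavia \cite{KS} for $\mr{PGL}_{4m+2}$, $\mr{PSO}_{4m+2}$ and $\mr{PSp}_{4m+2}$.

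For arbitrary $G$ and $p$, Kubrak and Prikhodko \cite{KP2} proved Totaro's inequality
\[
\dim H^n_\dR(BG/\F_p)\ge \dim H^n_\sing(BG(\C);\F_p),
\]
and Petrov \cite[Theorem 5.1]{Pet} proved that the Hodge-de Rham spectral sequence of $BG$ degenerates. The Hodge cohomology ring is finitely generated by a theorem of Touz\'e and van der Kallen \cite{TvdK}. As far as we know, its Krull dimension and its minimal primes at torsion primes have been determined only in examples where the cohomology was computed outright.

\subsection*{Main results}

Let $Y$ be the cocharacter lattice of a split maximal torus $T$, and let $W$ be the Weyl group. For a subspace $A\subset Y/p$, let $\Phi_A$ be the set of roots vanishing on $A$, let $W_A$ be the pointwise stabilizer of $A$, and put
\[
\pi(A):=W_A/W(\Phi_A).
\]
If $A$ is viewed as a subgroup of $T(\C)$, then $\pi(A)$ is the component group of its centralizer in $G(\C)$; see \cite{St}. A \emph{pair} $(A,E)$ consists of a subspace $A\subset Y/p$ and an elementary abelian $p$-subgroup $E\subset\pi(A)$. We write $(A,E)\le(A',E')$ if $A\subset A'$ and $E$ lies in the image of $E'$ under $\pi(A')\to\pi(A)$.

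\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic $p$, and let $H$ be either $H^*_\Hdg(BG/k)$ or $H^*_\dR(BG/k)$.
\begin{enumerate}
\item A class in $H$ is nilpotent if and only if its restriction to every subgroup of $G_k$ of the form $\mu_p^a\times(\Z/p)^b$ is nilpotent.
\item The minimal primes of $H$ are in natural bijection with the $W$-orbits of maximal pairs. The component of the spectrum attached to $(A,E)$ has dimension $\rk A+\rk E$. In particular,
\[
\dim H=\max_{A\subset Y/p}\big(\rk A+\rk_p\pi(A)\big).
\]
\end{enumerate}
\end{thm}

At odd primes this leads to an answer to Totaro's question up to nilpotents and $p$-th powers. Recall that a homomorphism of graded $\F_p$-algebras is an \emph{$F$-isomorphism} if its kernel consists of nilpotents and every homogeneous element of the target has a $p^N$-th power in the image, for some $N$.

\begin{thm}\label{odd}
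Let $p$ be odd. There are a natural multiplicative filtration on $H^*_\sing(BG(\C);\F_p)$ and $F$-isomorphisms of graded rings
\[
H^*_\dR(BG/\F_p)\simeq H^*_\Hdg(BG/\F_p)\hookleftarrow P\twoheadrightarrow \gr H^*_\sing(BG(\C);\F_p).
\]
In particular, all these rings have Krull dimension $\rk_pG(\C)$.
\end{thm}

Thus at odd primes the two sides of Totaro's inequality have the same order of growth. This is false for $p=2$, and Theorem \ref{main} shows why: in characteristic $2$ the element $-1\in W$ lifts to an involution even when it does not over $\C$. See Example \ref{two}.

\begin{rmk}
Unlike in topology, the restriction maps in Theorem \ref{main}(1) need not be finite, and the subgroups $\mu_p^a\times(\Z/p)^b$ need not account for all points of the spectrum. For $\mr{PGL}_2$ at $p=2$, restriction to $\mu_2\times\Z/2$ is, modulo nilpotents, the inclusion $k[t,st]\subset k[t,s]$. The theorem says that the points they do account for are dense.
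\end{rmk}

The proof of Theorem \ref{main} has two parts.

\textit{Part 1. All points of the spectrum.} Put $\mf t=Y\otimes k$ and $\mf g=\mr{Lie}\,G_k$. Descent along the classifying stack of a Borel subgroup identifies Hodge cohomology with the cohomology of a finite flat groupoid over $\mf t$, and we compute its stabilizers. For $x\in\mf t(k)$, let $A_x\subset Y/p$ be the smallest subspace with $x\in A_x\otimes k$. Let $L_x$ be the split reductive group with maximal torus $T$ and roots $\Phi_{A_x}$. Its mod $p$ Chow ring $\Ch(L_x)$ is a finite-dimensional Hopf algebra.

\begin{thm}[Stratification]\label{strat}
For $x\in\mf t(k)$ consider the finite group scheme
\[
K_x=\Spec\big(\Ch(L_x)\otimes k\big)\rtimes\pi(A_x).
\]
There is a finite homomorphism $H^*_\Hdg(BG/k)\to H^*(K_x,k)$. It maps the $k$-points of the spectrum of $H^*(K_x,k)$ bijectively onto those $k$-points of the spectrum of $H^*_\Hdg(BG/k)$ which lie over the image of $x$ in $\Spec\mc O(\mf g)^G$.
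\end{thm}

\textit{Part 2. Deforming infinitesimal subgroups.} By Suslin's detection theorem, the spectrum of $H^*(K_x,k)$ is controlled by subgroups $(\Z/p)^b\times\alpha_{p^m}$. We show that for $m>0$ such a subgroup always lies in a flat family of commutative group schemes along which the centralizer of $x$ becomes smaller. This is the heart of the paper (Sections \ref{sec:simple} and \ref{sec:main}), and it uses the classification of simple groups.

Theorem \ref{odd} is deduced in Section \ref{sec:odd} from the descent spectral sequence of $BT(\C)\to BG(\C)$.

Several ingredients are not new. The groupoid is the spectrum of the ring of Kostant and Kumar \cite{KK}; for its Hopf algebroid structure and its relation to $\Ch(G)$ see \cite{LXZ,PS}. The zeroth column of the descent spectral sequence is the ring of invariants of the divided difference operators, studied in \cite{HS}. The passage to fibres in Theorem \ref{strat} is modelled on Lau's treatment of finite group actions \cite{Lau}.

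\subsection*{Applications to representation theory}
By \cite[Corollary 2.2]{Tot}, $H^*_\Hdg(BG/k)$ is the rational cohomology ring $H^*(G,\Sym\mf g^\vee)$, up to regrading. We obtain the order of growth of this ring, and a cohomological form of Chevalley restriction: the map $H^*(G,\Sym\mf g^\vee)\to H^*(W,\Sym\mf t^\vee)$ has nilpotent kernel in every characteristic. See Section \ref{sec:app}.

\section{Preliminaries}

\subsection{Notation}
Throughout, $k$ is algebraically closed of characteristic $p$. We fix a Borel subgroup $B\supset T$, write $\Phi$ for the set of roots, and put $S=\mc O(\mf t)$. The subscripts $\scn$ and $\ad$ refer to the simply connected cover of the derived group and to the adjoint group. We abbreviate $\Phi_{A_x}$ and $\pi(A_x)$ to $\Phi_x$ and $\pi(x)$. Thus $\Phi_x$ is the set of roots vanishing at $x$, and $W_{A_x}$ is the stabilizer of $x$. We identify $\pi(A)$ with the subgroup of $W_A$ preserving the positive roots of $\Phi_A$.

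For a finitely generated graded-commutative $k$-algebra $H$, we write $\mc V(H)$ for the variety of $k$-points of its reduced quotient. For a finite group scheme $K$ we put $\mc V(K)=\mc V(H^*(K,k))$. If $E$ is an elementary abelian $p$-group, then $\mc V(E)=E_k:=E\otimes k$.

\subsection{Finite group schemes}
We use the following two theorems.

\begin{thm}[{\cite{TvdK}}]\label{cfg}
Let $\mr{GL}_N$ act on a finitely generated commutative $k$-algebra $O$. Then $H^*(\mr{GL}_N,O)$ is finitely generated, and $H^*(\mr{GL}_N,M)$ is a finite module over it for every finitely generated equivariant $O$-module $M$.
\end{thm}

In particular, $\mc V(K')\to\mc V(K)$ is finite for finite group schemes $K'\subset K$.

\begin{thm}[{\cite{Sus}}]\label{suslin}
Let $K$ be a finite group scheme over $k$. A class in $H^*(K,k)$ is nilpotent if, after every field extension, its restriction to every subgroup $(\Z/p)^b\times\alpha_{p^m}$ is nilpotent.
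\end{thm}

We call a finite flat group scheme \emph{additive} if it is commutative and its Verschiebung is zero. Finite flat subgroups of vector groups are additive. Over an integral base, a finite flat group scheme is additive as soon as its generic fibre is. We write $\A^1=\Spec k[\lambda]$, and $C_0$ for the fibre at $\lambda=0$ of a scheme $C$ over $\A^1$.

\begin{lemma}\label{special}
Let $C$ be an additive group scheme over $\A^1$. Then $H^n(C,k[\lambda])$ is a free $k[\lambda]$-module whose formation commutes with base change. In particular, a class which is nilpotent on the generic fibre is nilpotent on $C_0$.
\end{lemma}

\begin{proof}
The Cartier dual of a geometric fibre has height at most one. So the group algebra of the fibre is a truncated polynomial algebra on $d$ generators with vanishing $p$-th powers, where $p^d$ is the order of $C$. Hence the cobar complex of $C$ is a complex of finite free $k[\lambda]$-modules whose fibres all have the same Betti numbers.
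\end{proof}

\subsection{Chow rings of reductive groups}\label{chow}
By Grothendieck, $\Ch(G)$ is the quotient of $\Ch(G/B)$ by the first Chern classes of the characters of $T$. It is a Hopf subalgebra of $H^*(G(\C);\F_p)$, with degrees doubled; see \cite{Kac}. Put
\[
K(G):=\Spec(\Ch(G)\otimes k),\qquad \nu(G):=\dim\mr{Lie}\,K(G).
\]
So $\nu(G)$ is the minimal number of generators of $\Ch(G)$. Since $\Ch(G_\scn)=\Ch(G)/(\Ch^1(G))$, we have
\begin{equation}\label{nu}
\nu(G)=\rk_p\pi_1([G,G])+\nu(G_\scn).
\end{equation}

We recall the following facts from \cite{Kac}. For $p$ odd, $\Ch(G)=\F_p$ in types $B$, $C$ and $D$. For $p=2$ and $n=\lfloor (N-1)/2\rfloor$,
\begin{equation}\label{chso}
\Ch(\mr{SO}_N)=\F_2[z_1,\dots,z_n]/(z_i^2-z_{2i}),\qquad z_i:=0\ \text{ for } i>n .
\end{equation}
This is also the mod $2$ Chow ring of the maximal orthogonal Grassmannian, on which $\pm2z_i$ is the $i$-th Chern class of the tautological bundle. For adjoint exceptional groups the non-trivial cases are listed below, with $\deg x_i=i$.
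\[
\begin{array}{c|l|l}
p&G&\Ch(G)\\ \hline
2&G_2,\ F_4,\ E_6&\F_2[x_3]/(x_3^2)\\
2&E_7&\F_2[x_1,x_3,x_5,x_9]/(x_1^2,x_3^2,x_5^2,x_9^2)\\
2&E_8&\F_2[x_3,x_5,x_9,x_{15}]/(x_3^8,x_5^4,x_9^2,x_{15}^2)\\
3&F_4,\ E_7&\F_3[x_4]/(x_4^3)\\
3&E_6&\F_3[x_1,x_4]/(x_1^9,x_4^3)\\
3&E_8&\F_3[x_4,x_{10}]/(x_4^3,x_{10}^3)\\
5&E_8&\F_5[x_6]/(x_6^5)
\end{array}
\]
For every $G$ the generators of $\Ch(G)$ have degrees $\equiv1\pmod p$. The bracket and the $p$-operation of $\mr{Lie}\,K(G)$ therefore vanish for degree reasons, so that
\begin{equation}\label{frob}
\text{the Frobenius kernel of $K(G)$ is isomorphic to $\alpha_p^{\nu(G)}$.}
\end{equation}

We also need two reduced coproducts. For $E_8$ at $p=2$, the classes $x_3,x_5,x_9$ are primitive and, by \cite{IKT},
\begin{equation}\label{cope8}
\bar\Delta x_{15}=x_3^2\otimes x_9+x_5^2\otimes x_5+x_3^4\otimes x_3 .
\end{equation}
For adjoint $E_6$ at $p=3$ we have, by \cite{Kono},
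\begin{equation}\label{cope6}
\bar\Delta x_4=x_1^3\otimes x_1 .
\end{equation}
Finally, let $\iota$ generate $H^3(G(\C);\F_p)$. For $F_4$, $E_7$ and $E_8$ at odd $p$ we have $x_{p+1}=\beta P^1\iota$ and, where it occurs, $x_{10}=P^3x_4$, both up to units. For $E_8$ at $p=2$ we have $x_3=\iota^2$. See \cite[Chapter VII]{MT}.

\section{The descent groupoid}

\subsection{Construction}

\begin{constr}\label{groupoid}
Consider the cosimplicial graded ring
\[
R^n_\Z:=\CH_G^*\big((G/B)^{n+1}\big)=\CH^*_T\big((G/B)^n\big).
\]
It does not depend on the base field, and it agrees with the corresponding equivariant singular cohomology ring \cite{Bri,KK}. We have $R^0_\Z=\mc O(\mf t_\Z)$. The ring $R^1_\Z$ is free of rank $|W|$ over $R^0_\Z$, and $R^n_\Z$ is the $n$-fold tensor power of the bimodule $R^1_\Z$. Hence $\Spec R^\bullet_\Z$ is the nerve of a finite flat groupoid over $\mf t_\Z$. We put $R^\bullet=R^\bullet_\Z\otimes k$ and denote the groupoid over $k$ by
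\[
\Gamma=\Gamma_G\rightrightarrows\mf t .
\]
Its stabilizer at $x$ is denoted by $K_x$ or $K_x(G)$; Proposition \ref{stab} reconciles this with the notation of Theorem \ref{strat}. We write $\mc H=H^*(R^\bullet)$, and $\mc H^s_i$ for the part of cohomological degree $s$ and \emph{weight} (Chow degree) $i$.
\end{constr}

Restriction to $T$-fixed points gives a morphism from the action groupoid $W\times\mf t$ to $\Gamma$. We write $[w]_x\colon x\to wx$ for the resulting arrows. Over $\Z$ this morphism is finite and schematically dominant. So it is surjective on points, and identities between morphisms defined over $\Z$ can be checked on the arrows $[w]_x$. In particular the orbits of $\Gamma$ on $\mf t(k)$, which are the fibres of the finite surjection $\mf t\to\Spec\mc H^0$, are the $W$-orbits.

Every line bundle on $G/B$ has a $T_\ad$-linearization which is trivial at the base point. The equivariant Chern classes of these bundles define a morphism of weight one
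\[
\delta\colon\Gamma_{G_\ad}\to\mf t_\scn,\qquad \delta([w]_x)=wx-x .
\]
Here $w-1$ is regarded as a map $Y_\ad\to Y_\scn$. The morphism $\delta$ is additive under composition of arrows. We have $\Gamma_G=\mf t\times_{\mf t_\ad}\Gamma_{G_\ad}$ with respect to the source map, and the target of $(x,\gamma)$ is $x$ plus the image of $\delta(\gamma)$. Hence, if $\bar x\in\mf t_\ad$ is the image of $x$,
\begin{equation}\label{isog}
K_x(G)=\{\gamma\in K_{\bar x}(G_\ad):\ \delta(\gamma)\in\ker(\mf t_\scn\to\mf t)\}.
\end{equation}
Moreover $K_0(G)=K(G)$ as group schemes. Indeed, killing the characters of all $n+1$ factors in $R^n$ gives $\Ch(G^n)\otimes k$, with the cosimplicial structure coming from the nerve of $G$.

\begin{prop}\label{hodge}
There is an isomorphism of algebras $H^*_\Hdg(BG/k)\simeq\mc H$ which identifies $H^{i+s}(BG,\Omega^i)$ with $\mc H^s_i$. The same holds over $\F_p$.
\end{prop}

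\begin{proof}
We first recall the cycle map for a smooth $G$-variety $Z$. Let $V$ be a representation, and let $U\subset V$ be an open subset with free action whose complement has large codimension. The cohomology of $\Omega^i$ on a smooth quotient stack is that of the $i$-th exterior power of the cotangent complex \cite[Proposition 1.1.4]{KP1}, which is a complex of vector bundles in non-negative degrees. So $[(Z\times V)/G]$ and $(Z\times U)/G$ have the same Hodge cohomology in low degrees. The usual cycle map of $(Z\times U)/G$, followed by restriction to the zero section of $V$, gives a natural ring homomorphism
\[
\CH^i_G(Z)\otimes k\to H^i([Z/G],\Omega^i).
\]

Put $\mc Y_n=[(G/B)^{n+1}/G]$. The cycle map is an isomorphism onto the whole Hodge cohomology for $\mc Y_0=BB$ and for $(G/B)^n$, by \cite[Theorem 6.1, Propositions 5.1 and 7.1]{Tot}. The projection $\mc Y_n\to\mc Y_0$ is a bundle with fibre $(G/B)^n$, and the Schubert classes of the fibre extend to $\mc Y_n$. The Leray-Hirsch argument, applied to the filtration of $\Omega^i$ by forms from the base, now gives $R^n\simeq H^*_\Hdg(\mc Y_n/k)$. In particular,
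\begin{equation}\label{pure}
H^j(\mc Y_n,\Omega^i)=0\quad\text{for } j\ne i .
\end{equation}
Finally, $\mc Y_\bullet$ is the \v Cech nerve of the smooth surjection $BB\to BG$. By \eqref{pure}, its descent spectral sequence for $\Omega^i$ has only one non-zero row.
\end{proof}

\subsection{Stabilizers}

Let $x\in\mf t(k)$ and $L=L_x$. Over $\C$ the group $L$ is the connected centralizer of $A_x$. The inclusion of its flag variety in $G/B$ induces a morphism $\Gamma_L\to\Gamma_G$. The group $\pi(x)$ acts on the based root datum of $L$, hence on $\Gamma_L$. Together with the arrows $[w]$ we get a morphism of groupoids over $\mf t$
\begin{equation}\label{LtoG}
\Gamma_L\rtimes\pi(x)\to\Gamma_G .
\end{equation}

\begin{prop}\label{stab}
The morphism \eqref{LtoG} induces an isomorphism $K(L)\rtimes\pi(x)\simeq K_x(G)$.
\end{prop}

\begin{proof}
The fixed locus $Z$ of $A_x$ in the complex flag variety is the disjoint union of the orbits $Lw^{-1}B/B$, where $w$ runs over the elements with $w\Phi_x^+\subset\Phi^+$. Each orbit is a copy of the flag variety of $L$. The locus $Z$ meets every Schubert cell in the linear subspace spanned by the weights in $\Phi_x$.

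In the Schubert bases, the pushforward $\Ch_T(Z)\to\Ch_T(G/B)$ is therefore triangular, and its diagonal entries are products of roots outside $\Phi_x$. The same holds for multiplication by the Euler class of the normal bundle of $Z$. These roots do not vanish at $x$. So restriction to $Z$ becomes an isomorphism after localizing $S$ at $x$.

This means that the scheme of arrows of $\Gamma_G$ with source $x$ is the disjoint union of the translates by $[w]$ of the scheme of arrows of $\Gamma_L$ with source $x$. Since $x$ maps to $0$ in the adjoint Cartan algebra of $L$, the latter scheme has a single point, and $K_x(L)=K(L)$ by \eqref{isog}. The translate by $[w]$ meets $K_x(G)$ exactly when $wx=x$, that is, when $w\in\pi(x)$.
\end{proof}

The proof, applied to a general $x$, also shows that $W\times\mf t\to\Gamma$ is schematically dominant over $k$ if no root vanishes identically on $\mf t$.

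\begin{proof}[Proof of Theorem \ref{strat}]
Let $\mc X=[\mf t/\Gamma]$, so that $\mc H=H^*(\mc X,\mc O)$. The direct image of $\mc O_{\mf t}$ is a vector bundle of rank $N=|W|$ on $\mc X$, and all stabilizers act faithfully on its fibres. Its frame bundle is thus the quotient of an affine scheme by a finite flat equivalence relation, so it is affine. Hence $\mc X=[\Spec O/\mr{GL}_N]$ with $O$ of finite type. By Theorem \ref{cfg}, restriction to the closed substack $BK_x$ is finite.

Write $H(-)=H^*(\mr{GL}_N,-)$. We make two observations about a finitely generated $\mr{GL}_N$-algebra $O'$.

(a) If $I$ is a nilpotent invariant ideal, then $H(O')\to H(O'/I)$ is an $F$-isomorphism. Indeed, we may assume $I^2=0$. Then the kernel has square zero, and the boundary map is a derivation, so it kills $p$-th powers.

(b) If $f$ is an invariant non-zero-divisor, then $H(O')/f\to H(O'/f)$ is an $F$-isomorphism. It is injective by the long exact sequence. Choose $m$ such that $f^m$ kills all $f$-power torsion in $H(O')$. By (a), a $p^e$-th power of a given class in $H(O'/f)$ lifts to $H(O'/f^{m+1})$. The boundary of this power is $f^m$ times the boundary of the lift. The latter boundary is $f$-power torsion, so the power comes from $H(O')$.

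Now let $h_1,\dots,h_r$ be a homogeneous system of parameters of $\mc H^0=\mc O(\mf g)^G$, and put $f_i=h_i-h_i(x)$. These elements form a regular sequence in $S$, hence in $O$. The reduced substack of their zero locus is a finite disjoint union of stacks $BK_y$, one for each $W$-orbit of zeros in $\mf t(k)$. By (b) and (a), the zero locus of the $f_i$ in $\mc V(\mc H)$ is the disjoint union of the $\mc V(K_y)$. Only $\mc V(K_x)$ lies over the image of $x$, and Proposition \ref{stab} completes the proof.
\end{proof}

\section{Deformation of infinitesimal subgroups: simple groups}\label{sec:simple}

In this section $G$ is simple and adjoint, and $\mf z=\ker(\mf t_\scn\to\mf t)$. For $v\in Y_\scn$, let $\mc K_v$ be the group scheme over $\A^1$ with fibres $K_{\lambda v}(G)$. It is graded, with $\lambda$ of weight one, and $\delta$ gives a homomorphism $\mc K_v\to\mf z$. For $d\ge1$, let $N_d\subset\Ga\times\A^1$ be the following deformation of $\alpha_{p^d}$:
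\[
N_d:=\{y:\ (y^p-\lambda^{p-1}y)^{p^{d-1}}=0\}.
\]
It contains the constant subgroup $\alpha_{p^{d-1}}$.

\begin{prop}\label{key}
Assume that $(G,p)\ne(\mr{PGL}_2,2)$. Let $\Sigma$ be a $p$-group of diagram automorphisms, and let $D\simeq\alpha_{p^m}$, $m\geq1$, be a subgroup of $K(G)^\Sigma$. Then there are $v\in Y_\scn^\Sigma$ with $\Phi_v\ne\Phi$, and an additive subgroup $C\subset\mc K_v^\Sigma$ with $D\subset C_0$, such that $\delta$ induces a faithfully flat map from $C$ to a subgroup $Q\subset\mf z\times\A^1$ of one of the following kinds:
\begin{enumerate}
\item[(i)] $Q=Q_0\times\A^1$ is constant;
\item[(ii)] $Q=\ell\otimes N_d$ for a line $\ell\subset Y_\scn/p$, where $d\ge2$ if $p=2$.
\end{enumerate}
\end{prop}

The proof occupies the rest of the section. Only groups with $K(G)\neq1$ need to be considered.

\subsection{Linear and symplectic groups}\label{AC}

By Borel's presentation, $\Gamma_{\mr{GL}_n}$ is the scheme of pairs $(t,t')$ with $\prod(u-t_i)=\prod(u-t'_i)$. Hence $\delta$ identifies
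\begin{equation}\label{typeA}
K_t(\mr{PGL}_n)=\{y\in\Ga:\ f(u+y)=f(u)\},\qquad f=\prod(u-t_i).
\end{equation}
Let $p^d$ be the largest power of $p$ dividing $n$, so that $K(G)=\alpha_{p^d}$. The group $\Sigma$ acts trivially on the line $\mf z$, hence on $\mc K_v$.
\begin{itemize}
\item If $p$ is odd, choose $v$ whose coordinates take each value mod $p$ exactly $n/p$ times. If $p=2$ and $d\ge2$, take $v=(1^{n/4},0^{n/2},(-1)^{n/4})$, where exponents denote repetition. In both cases $f=(u^p-\lambda^{p-1}u)^{n/p}$, and $C=\mc K_v=N_d$ works.
\item If $p=2$ and $d=1$, then $n\ge6$. Take $v=(1,0,\dots,0,-1)$. Then $f$ is a square, and the constant group $C=\alpha_2$ works.
\end{itemize}

For $\mr{PSp}_{2n}$ with $p=2$ and $n\ge2$, Borel's presentation gives in the same way
\[
K_t(\mr{PSp}_{2n})=\Big\{y:\ \prod(u+t_i^2+y^2)=\prod(u+t_i^2)\Big\},\qquad t\in\mf t_\scn=\A^n .
\]
Thus $K(G)=\alpha_{2^d}$, where $2^d$ exactly divides $2n$. If $n$ is even, take $v=(1^{n/2},0^{n/2})$ and $C=\mc K_v=N_d$. If $n$ is odd, take $v=(1,0,\dots,0)$ and $C=\alpha_2$.

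\subsection{Subgroups of height one}\label{heightone}

We prove the proposition when $D\simeq\alpha_p$ and $(G,p)$ occurs in the table below. For $p=2$ let $v$ be the coroot of the highest root. For odd $p$ let $v$ be the indicated fundamental coweight, in Bourbaki's numbering; it lies in $Y_\scn$. The last column gives the two terms of \eqref{nu} for $L_v$.
\[
\begin{array}{c|l|c|l|l}
p&G&v&\Phi_v&\nu(L_v)\\ \hline
2&D_r,\ r\ge 4\text{ even}&&D_2+D_{r-2}&3+(r/2-2)\\
2&G_2&&A_1+A_1&1+0\\
2&F_4&&A_1+C_3&1+0\\
2&E_6&&A_1+A_5&1+0\\
2&E_7&&A_1+D_6&2+2\\
2&E_8&&A_1+E_7&1+3\\
3&F_4&\omega_2^\vee&A_2+A_2&1+0\\
3&E_6&\omega_4^\vee&A_2+A_2+A_2&2+0\\
3&E_7&\omega_3^\vee&A_2+A_5&1+0\\
3&E_8&\omega_7^\vee&A_2+E_6&1+1\\
5&E_8&\omega_5^\vee&A_4+A_4&1+0
\end{array}
\]
In every row $\nu(L_v)=\nu(G)$. Let $C$ be the Frobenius kernel of $\mc K_v$. By Proposition \ref{stab} all its fibres have order $p^{\nu(G)}$, so it is flat. By \eqref{frob} it is additive, and $D\subset C_0$.

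The coordinate ring of $C$ is the quotient of $\Sym(M)$ by the $p$-th powers of elements of $M$, where the module $M$ of primitive elements is a graded free $k[\lambda]$-module generated in positive weights. The components of $\delta$ lie in $M_1$, and $M_1\otimes_kk[\lambda]$ is a direct summand of $M$. So we are in case (i).

For $E_6$ at $p=2$, the diagram automorphism acts on the rank one module $M$ by a unit of square one, hence trivially. For $D_r$ we will only use this subsection with $\Sigma=1$.

\subsection{Exceptional groups}\label{exc}

By \S\ref{chow}, $K(G)$ has height one except for $E_6$ at $p=3$ and $E_8$ at $p=2$. So only these two cases remain.

For $E_6$ at $p=3$, commutativity of $D$ and \eqref{cope6} give $x_1^3\otimes x_1=x_1\otimes x_1^3$ on $D\times D$. As $x_1$ is nilpotent, this forces $x_1^3=0$ on $D$. So $D$ has height one.

For $E_8$ at $p=2$, let $D'\subset K(G)$ be any additive subgroup. By \eqref{cope8}, on $D'\times D'$ we have
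\[
x_3^2\otimes x_9+x_9\otimes x_3^2+x_5^2\otimes x_5+x_5\otimes x_5^2+x_3^4\otimes x_3+x_3\otimes x_3^4=0 .
\]
Contract the first factor with a linear form $\theta$ on $\mc O(D')$. The fourth power of the resulting relation is $\theta(x_3^4)^4x_3^4=0$. As $\theta$ is arbitrary, $x_3^4=0$ on $D'$. The square of the relation is then $\theta(x_5^2)^2x_5^2=0$, so $x_5^2=0$ on $D'$.

Now \eqref{cope8} says that the cup product of $x_3^2$ and $x_9$, viewed as elements of $H^1(D',k)$, is zero. Since $H^*(D',k)$ is a polynomial ring, one of them vanishes. Therefore $D'$ either has height at most one, or lies in the subgroup of order $16$
\[
K':=\{x_3^4=x_5^2=x_9=0\}.
\]

It remains to deform $K'$. Take $v=\omega_1^\vee$, so that $L_v$ has type $D_8$. The group $K(\mr{Spin}_{16})\subset K(L_v)$ has order $16$ by \eqref{chso}, and it is additive by Lemma \ref{so}(a) below. The morphism \eqref{LtoG} gives a homomorphism
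\[
K(\mr{Spin}_{16})\times\A^1\to\mc K_v
\]
which is a closed immersion for $\lambda\ne0$. Let $C$ be the closure of its generic image. Then $C_0$ is additive of order $16$, and it contains the image of $K(\mr{Spin}_{16})\to K(E_8)$.

The homomorphism $\mr{Spin}_{16}\to E_8$ has Dynkin index one, so it induces an isomorphism on $H^3$. Hence $x_3=\iota^2$ restricts to $z_3$, whose square $z_6$ is non-zero. So $C_0$ does not have height one, and $C_0=K'$. Since $\mf z=0$, we are in case (i).

\subsection{Orthogonal groups}

Let $p=2$, and let $G$ be the adjoint group of $\mr{SO}_N$, where $N\ge7$ equals $2r$ or $2r+1$. Put $n=\lfloor(N-1)/2\rfloor$. We use the standard coordinates $t_1,\dots,t_r$ on the Cartan algebra of $\mr{SO}_N$. For $N=2r$, let $\sigma$ be the diagram automorphism changing the sign of the last coordinate. We may assume $\Sigma\subset\langle\sigma\rangle$, using triality if $N=8$.

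\begin{lemma}\label{so}
(a) The stabilizers $K_t(\mr{SO}_N)$ form an additive group scheme of order $2^n$ over $\A^r$.

(b) Let $N=2r$ and $f=\prod(u+t_i)$. The points of $K_t(G)$ with values in a $k$-algebra $\Lambda$ are the pairs $(e,y)$ of the following form. The element $y\in\Lambda$ satisfies $f(u+y)=f(u)$, and $e$ is a linear form on $\Lambda[u]/(f)$ whose values $e_m=e(u^m)$ satisfy
\[
e_0=0,\qquad e_{2m}=e_m^2 .
\]
The group law is $(e,y)(e',y')=(y'\cdot e+e',\,y+y')$, where $(y\cdot e)(g):=e(g(u+y))$. The subgroup $K_t(\mr{SO}_N)$ is given by $y=0$, and the components of $\delta$ span the same $\F_2$-vector space as $y$ and $e_1$. At $t=0$ we have $\sigma(e,y)=(e+y\cdot\mr{ev}_0-\mr{ev}_0,\,y)$, where $\mr{ev}_0(g)=g(0)$.
\end{lemma}

\begin{proof}
We work with $\Gamma=\Gamma_{\mr{SO}_N}$ and write $t$, $t'$ for source and target. No root vanishes mod $2$, so identities on $\Gamma$ can be checked on the arrows $[w]_t$.

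(a) The flag variety is the bundle of complete flags in the tautological bundle $\mc E$ on the maximal orthogonal Grassmannian $\mr{OG}$. So $R^1$ is obtained from $\Ch_T(\mr{OG})\otimes k$ by adjoining the Chern roots $t'_i$ of $\mc E$. Modulo $2$, the Chern classes of $\mc E$ are the elementary symmetric functions of the $t_i$. Hence the subscheme $\{t'=t\}$ of $\Gamma$ is $\Spec(\Ch_T(\mr{OG})\otimes k)$, which is flat of degree $2^n$. Its generic fibre is the group of sign changes in $W$, so it is additive.

(b) For $m$ odd, the element $\sum_i(t_i^m-t_i'^m)\in R^1_\Z$ vanishes mod $2$. Let $e_m\in R^1$ be the reduction of one half of it, and put $e_0=0$ and $e_{2m}=e_m^2$. For all $m$,
\[
e_m([w]_t)=\sum_{i\in I(w)}t_i^m,
\]
where $I(w)$ is the set of coordinates whose sign is changed by $w$. This formula shows that the linear form $e\colon u^m\mapsto e_m$ has the following properties:
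\begin{itemize}
\item it kills the ideal $(f)$ and is additive under composition of arrows;
\item it becomes $y\cdot e$ when the arrow is translated by $(y,\dots,y)$;
\item it vanishes on the image of the groupoid of the Levi subgroup $\mr{GL}_r$;
\item $e_m(\sigma\gamma\sigma)=e_m(\gamma)+t_r^m+t_r'^m$.
\end{itemize}

By Newton's identities, $e_m$ restricts to $z_m$ on $K(\mr{SO}_N)$. By the graded Nakayama lemma, $e_1,\dots,e_{r-1}$ generate the $S$-algebra $\Ch_T(\mr{OG})\otimes k$. The relations $e_m^2=e(u^{2m})$ define an $S$-algebra spanned by $2^{r-1}$ monomials, so they give a presentation. This describes $K_t(\mr{SO}_N)$.

The group $K_t(G)$ consists of the arrows of $\Gamma$ with $t'=t+(y,\dots,y)$ for some $y$. The morphism $(t,t')\colon\Gamma\to\Gamma_{\mr{GL}_r}$ is split by the Levi subgroup. Hence $K_t(G)=K_t(\mr{SO}_N)\rtimes K_t(\mr{PGL}_r)$, and we apply \eqref{typeA}. Finally, the component of $\delta$ at a weight of the vector representation is $y$, and its component at the weight $(\frac12,\dots,\frac12)$ is $e_1$.
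\end{proof}

\textit{Case 1: $D\subset K(\mr{SO}_N)$.} Define $d\ge2$ by $2^{d-1}\le n<2^d$. Put $a=2^{d-1}$ and $v=(1^a,0^{r-a})$, and let $C$ be the family $K_{\lambda v}(\mr{SO}_N)$. It is additive by Lemma \ref{so}(a). If $N=2r$, then $\sigma$ fixes $v$, and it acts trivially on $C$ because sign changes commute.

By \eqref{isog}, $\delta$ maps $C$ to $\ell\otimes\Ga$, where $\ell$ is the kernel of the map from $Y_\scn/2$ to the mod $2$ cocharacter lattice of $\mr{SO}_N$. On $C_0$ this map is $z_1$, so its image is $\alpha_{2^d}$. For $\lambda\ne0$ the identity component of the fibre is $K(\mr{SO}_{2a})\times K(\mr{SO}_{N-2a})$. By \eqref{chso}, every function of weight one on it has vanishing $a$-th power. The $k$-points of the fibre are sent to $\F_2\lambda$. Hence $\delta$ maps $C$ to $\ell\otimes N_d$. This map is faithfully flat over $\lambda=0$, so it is faithfully flat near $0$, and then everywhere by homogeneity. We are in case (ii).

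\smallskip
\textit{Case 2: $D\not\subset K(\mr{SO}_N)$.} Then $N=2r$, and $y$ maps $D$ onto $\alpha_q$ for some $q=2^j\ge2$ dividing $r$. As $\sigma$ replaces $e_1$ by $e_1+y$, we have $\Sigma=1$. So we are free to replace $D$ by $\sigma D$. We claim that, after doing so if necessary,
\begin{equation}\label{inv}
e_m=0\ \text{ on $D$ for all } m\not\equiv-1\pmod q .
\end{equation}

Let $M=(k[u]/u^r)^\vee$. As an $\alpha_q$-module it is a sum of $r/q$ regular representations. Its invariants are the forms satisfying \eqref{inv}. The map $e\colon D\to M$ is a $1$-cocycle. Since $D$ is commutative, the restriction of $e$ to $\ker(y)$ is a homomorphism into the invariants. As $D\simeq\alpha_{2^m}$, it extends to a homomorphism $h$ from $D$ into the invariants. Then $e-h$ descends to a cocycle on $\alpha_q$, which is a coboundary. So
\[
e=h+y\cdot\omega-\omega\qquad\text{for some }\omega\in M .
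\]
Write $\omega_m=\omega(u^m)$. For $l\not\equiv-1\pmod q$ we have $h_l=h_{2l}=0$, and hence
\begin{equation}\label{omega}
e_l=\sum_{1\le i<q}\binom li y^i\omega_{l-i},\qquad
0=e_{2l}-e_l^2=\sum_{1\le i<q/2}\binom li y^{2i}\big(\omega_{2(l-i)}-\omega_{l-i}^2\big).
\end{equation}

Let $J$ be the set of integers $m\ge0$ with at least two zeros among their last $j$ binary digits. For $m\in J$, let $i$ be the place value of the lowest zero digit, and put $l=m+i$. Then $i<q/2$, the coefficient $\binom li$ is odd, and $l\not\equiv-1\pmod q$. So \eqref{omega} gives $\omega_{2m}=\omega_m^2$.

The set $J$ is closed under doubling, and $\omega_m=0$ for $m\ge r$. Hence $\omega_m=0$ for all positive $m\in J$. If $0\in J$, then $\omega_0\in\{0,1\}$, and applying $\sigma$ adds $\mr{ev}_0$ to $\omega$. So we may assume that $\omega_m=0$ for all $m\in J$. In the first sum in \eqref{omega}, $l-i$ lies in $J$ whenever $\binom li$ is odd. This proves \eqref{inv}.

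If $j=1$, then $y^2=0$ and $e_m^2=e_{2m}=0$ on $D$. So $D$ has height one, and \S\ref{heightone} applies.

Let $j\ge2$, and take $v=(1^{r/2},0^{r/2})$. Then $f=\varphi^{r/q}$, where $\varphi=(u^2+\lambda u)^{q/2}$ is the equation of $N_j$. So $k[\lambda,u]/(f)$ is a sum of $r/q$ regular representations of $N_j$. The $N_j$-invariant linear forms on it make up a vector bundle of rank $r/q$, compatibly with base change. Since $\alpha_2\subset N_j$, an invariant form kills $u^{2m}=\frac{d}{du}u^{2m+1}$. The equations of Lemma \ref{so}(b) for such a form thus reduce to $e_m^2=0$. Therefore
\[
C:=\{(e,y)\in\mc K_v:\ y\in N_j,\ e\text{ is $N_j$-invariant}\}\simeq\alpha_2^{r/q}\times N_j
\]
is additive, and $D\subset C_0$ by \eqref{inv}. The function $e_1$ has weight one and vanishes on $C_0$ and on the unit section, so it vanishes on $C$. Hence $\delta$ is the projection onto $N_j$, and we are in case (ii). This completes the proof of Proposition \ref{key}. \qed

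\section{Proof of Theorem \ref{main}}\label{sec:main}

We return to an arbitrary reductive group $G$. Here we treat Hodge cohomology; the passage to de Rham cohomology is in Appendix \ref{app}.

\subsection{Deformation in the general case}

\begin{prop}\label{deform}
Let $x\in\mf t(k)$, and let $E\times D\subset K_x$ be a subgroup with $E$ elementary abelian and $D\simeq\alpha_{p^m}$, $m\ge1$. Then there are $v\in\mf t(k)$ with $\Phi_x\not\subset\Phi_v$, an additive group scheme $C$ over $\A^1$, and a homomorphism from $C$ to the stabilizer of $x+\lambda v$, such that the inclusion $E\times D\subset K_x$ factors through $C_0$.
\end{prop}

\begin{proof}
Put $L=L_x$. By Proposition \ref{stab}, $E\subset\pi(x)$ and $D\subset K(L)^E$. By \eqref{isog}, $K_{x+\lambda v}(L)=K_{\lambda v}(L)$. So it is enough to find $v\in\mf t^E$ with $\Phi_x\not\subset\Phi_v$ and an additive family $C'\subset K_{\lambda v}(L)^E$ with $D\subset C'_0$. We then take $C=E\times C'$ and apply \eqref{LtoG}.

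The group $E$ permutes the simple factors of $L_\ad$. Let $L_i$, $i\in I$, represent the orbits of factors on which $D$ has non-trivial image, and let $D_i\subset K(L_i)$ be that image. The stabilizer of $L_i$ in $E$ acts on it through a $p$-group $\Sigma_i$ of diagram automorphisms, which fixes $D_i$. Call $i$ \emph{small} if $p=2$ and $L_i=\mr{PGL}_2$.

\smallskip
\textit{Step 1: some $i\in I$ is not small.} Let $U\subset\bigoplus_{i\in I}(Y_{i,\scn}/p)^{\Sigma_i}$ consist of the tuples whose orbit sums add up to zero in $Y/p$.

For each $i$ which is not small, Proposition \ref{key} gives data $(v_i,C_i,Q_i)$. We will keep these data for $i$ in a non-empty set $I'$. For $i\notin I'$ we will use instead $v_i=0$ and the constant groups $C_i=D_i$ and $Q_i=\delta(D_i)$. Let $v\in\mf t^E$ be the sum of the orbit sums of the $v_i$. It does not annihilate $\Phi_x$. By \eqref{isog}, the preimage $C'\subset\prod C_i$ of
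\[
Q':=\Big(\prod Q_i\Big)\cap(U\otimes\Ga)
\]
is a subgroup of $K_{\lambda v}(L)^E$, and $D\subset C'_0$. Since $\prod C_i\to\prod Q_i$ is flat, $C'$ is additive provided that $Q'$ is flat over $\A^1$. It remains to choose $I'$ so that this holds.

If case (i) of Proposition \ref{key} occurs for some $i$, take $I'=\{i\}$. Then $Q'$ is constant.

Otherwise case (ii) occurs, with some integer $d_i$, for every $i$ which is not small. Let $d$ be the largest of these integers, and put $I'=\{i:d_i=d\}$. Each $Q_i$ is then a subgroup of $\ell_i\otimes\Ga\simeq\Ga$ for a line $\ell_i$. It equals $N_d$ for $i\in I'$, and it is a constant subgroup of $\alpha_{p^{d-1}}$ for $i\notin I'$. For small $i$ the last assertion uses that $d\ge2$.

So we can order $I$ in such a way that the groups $Q_i\subset\Ga$ increase. Take a basis $(b_s)$ of $U\cap\bigoplus\ell_i$ in reduced echelon form, and let $i_s$ be the position of the first non-zero coordinate of $b_s$. Then $\sum y_sb_s$ lies in $\prod Q_i$ if and only if $y_s\in Q_{i_s}$ for all $s$. Thus $Q'\simeq\prod_sQ_{i_s}$ is flat.

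\smallskip
\textit{Step 2: every $i\in I$ is small.} Let $\beta_j$ be the simple roots of all factors of type $A_1$. By \eqref{typeA}, the stabilizer of a point $t$ in the $j$-th factor is $\{y_j:y_j^2=\beta_j(t)y_j\}$, and $\delta=\sum y_j\beta_j^\vee$. So
\[
D=\{(c_jy)_j:\ y^2=0\}
\]
for a non-zero vector $c=(c_j)$ over $k$. By \eqref{isog}, $c$ lies in $U'\otimes k$, where $U'$ is the space of $E$-invariant vectors $(a_j)$ over $\F_2$ with $\sum_{a_j\ne0}\beta_j^\vee\in2Y$.

For $(a_j)\in U'$, the cocharacter $\frac12\sum_{a_j\neq0}\beta_j^\vee$ is $E$-invariant and pairs to $a_j$ with $\beta_j$. A linear combination of these cocharacters gives $v\in\mf t^E$ with $\beta_j(v)=c_j$ for all $j$. We take $C'=\{(c_jy)_j:y\in N_1\}$.
\end{proof}

\subsection{Detection of nilpotence}

For a pair $(A,E)$, the arrows $[w]_x$ with $w\in E$ and $x\in A_k$ define a homomorphism
\[
\rho_{A,E}\colon\mc H\to\mc O(A_k)\otimes H^*(E,k).
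\]

\begin{thm}\label{detect}
A class $\zeta\in\mc H$ is nilpotent if $\rho_{A,E}(\zeta)$ is nilpotent for every pair $(A,E)$.
\end{thm}

\begin{proof}
Suppose that $\zeta$ is not nilpotent. By Theorem \ref{strat}, its restriction to some $K_x$ is not nilpotent. Among all such points $x$, over all algebraically closed extensions of $k$, choose one for which $\Phi_x$ has the fewest elements.

By Theorem \ref{suslin}, after enlarging the field, $\zeta$ is not nilpotent on some subgroup $E\times\alpha_{p^m}\subset K_x$. The hypothesis for the pair $(A_x,E)$ excludes $m=0$. Let $v$ and $C$ be as in Proposition \ref{deform}. By Lemma \ref{special}, $\zeta$ is not nilpotent on the generic fibre of $C$. So it is not nilpotent on $K_{x+\lambda v}$ for $\lambda$ transcendental. But $\Phi_{x+\lambda v}=\Phi_x\cap\Phi_v$ is smaller than $\Phi_x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
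Let $(A,E)$ be a pair. The group $T(k)$ is uniquely $p$-divisible, so $H^2(E,T(k))=0$ and $E$ lifts to the normalizer of $T$. The lift commutes with $\mu_A:=A\otimes\mu_p\subset T$, and we obtain a subgroup $\mu_A\times E\subset G_k$.

By \cite[Propositions 5.1 and 10.1]{Tot}, the Hodge cohomology of $B(\mu_A\times E)$ is the tensor product of $\mc O(A_k)\otimes H^*(E,k)$ with an exterior algebra. The equivariant map $E\to G/B$ gives a morphism from the \v Cech nerve of $B\mu_A\to B(\mu_A\times E)$ to $\mc Y_\bullet$. Comparing descent spectral sequences, we see that restriction to $\mu_A\times E$, followed by killing the exterior generators, is $\rho_{A,E}$. Now apply Theorem \ref{detect}.
\end{proof}

\subsection{Irreducible components}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $Z_{A,E}\subset\mc V(\mc H)$ be the closure of the image of $A_k\times E_k$. These finitely many irreducible subvarieties cover $\mc V(\mc H)$, by Theorem \ref{detect}. Let $A_k^\circ\subset A_k$ be the dense open set of points $x$ with $A_x=A$. For such $x$ the group $E$ embeds in $K_x$. So $A_k^\circ\times E_k\to\mc V(\mc H)$ has finite fibres, and $\dim Z_{A,E}=\rk A+\rk E$.

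It remains to show that $Z_{A,E}\subset Z_{A',E'}$ if and only if some $W$-conjugate of $(A,E)$ is $\le(A',E')$. Conjugate pairs give the same subvariety, because they define isomorphic maps to $\mc X$. If $(A,E)\le(A',E')$ and $x\in A_k^\circ$, then the image of $E'$ in $K_x(k)=\pi(A)$ contains $E$. Hence $Z_{A,E}\subset Z_{A',E'}$.

Conversely, assume this inclusion. Let $\xi$ be the image of a point $(x,s)$, where $x\in A_k^\circ$ and $s\in E_k$ lies in no proper $\F_p$-rational subspace. There are a smooth affine curve $\Delta$, a point $0\in\Delta$ and a morphism $\Delta\to\mc V(\mc H)$ sending $0$ to $\xi$, which lifts away from $0$ to a morphism $(x',s')$ into $A'^{\circ}_k\times E'_k$. Since $\mf t\to\Spec\mc H^0$ is finite, $x'$ extends over $0$. After conjugating $(A,E)$ we may assume that $x'(0)=x$. Then $A\subset A'$.

Let $C$ be the closure of $E'$ in the stabilizer of $x'$. It is finite and flat over $\Delta$, and $C_0(k)$ is the image of $E'$ in $\pi(A)$. The morphism $BC\to\mc X\times\Delta$ is finite. By Theorem \ref{cfg}, $H^*(BC,\mc O)$ is finite over $\mc H\otimes\mc O(\Delta)$. So our curve lifts to the spectrum of $H^*(BC,\mc O)$. By Lemma \ref{special}, whose proof applies over any smooth curve, $\xi$ comes from $\mc V(C_0)$.

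By Theorem \ref{strat} we may regard $\xi$ as a point of $\mc V(K_x)$. Its image in $\mc V(\pi(A))$ comes both from $s\in\mc V(E)$ and from $\mc V(C_0(k))$. By Quillen's stratification for the finite group $\pi(A)$ \cite{Q1} and the choice of $s$, the group $E$ is conjugate in $\pi(A)$ to a subgroup of $C_0(k)$.
\end{proof}

\section{Comparison with singular cohomology}\label{sec:odd}

In this section $p$ is odd, $\mc H$ denotes $H^*_\Hdg(BG/\F_p)$, and singular cohomology has coefficients in $\F_p$. The descent spectral sequence of $BT(\C)\to BG(\C)$ has first page $R^\bullet_\Z/p$. By Proposition \ref{hodge} it is a multiplicative spectral sequence
\begin{equation}\label{ss}
E_2^{s,2i}=\mc H^s_i\ \Longrightarrow\ H_\sing^{s+2i}(BG(\C)).
\end{equation}
Let $P\subset\mc H$ be the subalgebra of permanent cycles. It surjects onto $\gr H^*_\sing(BG(\C))$.

\begin{lemma}\label{bound}
The kernel of $P\to\gr H^*_\sing(BG(\C))$ consists of nilpotents.
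\end{lemma}

\begin{proof}
Let $(A,E)$ be a pair. The Tits group is an extension of $W$ by a $2$-group inside the normalizer of $T(\C)$. So $E$ lifts to it, and we get a subgroup $A\times E\subset G(\C)$. Then \eqref{ss} maps to the descent spectral sequence of $BA\to B(A\times E)$. The latter degenerates, and it filters $H^*(E)\otimes H^*(A)$ by the degree in $E$. On second pages the map is $\rho_{A,E}$, followed by the inclusion of the polynomial part of $H^*(A)$. So every $\rho_{A,E}$ kills the boundaries of \eqref{ss}, and Theorem \ref{detect} applies.
\end{proof}

We now construct permanent cycles. Let $b\in H^2(\Ga,\F_p)$ be the class of the cocycle $((y+y')^p-y^p-y'^p)/p$.

\begin{lemma}\label{susp}
Suppose that $z\in\Ch^i(G)$ is the cohomology suspension of a class $\kappa\in H^{2i+1}_\sing(BG(\C))$. View the primitive element $z$ as a homomorphism $K(G)\to\Ga$. Then some element of $P$ restricts to $z^*b$ on $K(G)$, modulo nilpotents.
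\end{lemma}

\begin{proof}
The class $\kappa$ has odd degree, so it has filtration at least $1$. Let $\bar\kappa\in\mc H^1_i$ be its leading term, represented by a cocycle $\Gamma\to\Ga$. The projection $G\to G/B$ maps \eqref{ss} to the bar spectral sequence of $G(\C)$, whose edge map is the suspension. Hence $\bar\kappa$ restricts to $\pm z$ on $K(G)$.

The class $\beta P^i\kappa$ has even degree and vanishes on $BT(\C)$, so it has filtration at least $2$. Let $\zeta\in P\cap\mc H^2_{pi}$ represent it. We show that $\zeta=\pm\bar\kappa^*b$ modulo nilpotents. By Theorem \ref{detect} we may check this after applying $\rho_{A,E}$.

Choose a basis $(a_j)$ of $H^1(A)$ and a basis $(e_l)$ of $H^1(E)$. Modulo terms of exterior degree at least $3$, write
\[
\kappa|_{A\times E}=\sum a_jf_j+\sum e_lg_l,
\]
where $f_j$ and $g_l$ are polynomials of degree $i$ in the Bocksteins of the basis elements. Modulo nilpotents,
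\[
\beta P^i\kappa|_{A\times E}=\sum\beta(a_j)f_j^p+\sum\beta(e_l)g_l^p .
\]
As $\kappa|_A=0$, we have $f_j|_A=0$, so $f_j^p$ has filtration at least $2p$. Therefore
\[
\rho_{A,E}(\bar\kappa)=\sum e_l\cdot g_l|_A,\qquad \rho_{A,E}(\zeta)\equiv\sum\beta(e_l)\,(g_l|_A)^p .
\]
Up to a universal sign and nilpotents, the second class is the pullback of $b$ along the first.
\end{proof}

One further class is needed, because $x_4$ is not primitive in \eqref{cope6}.

\begin{lemma}\label{euler}
Let $G$ be adjoint of type $E_6$ and $p=3$. Then some element of $P\cap\mc H^6_{36}$ is not nilpotent on $K(G_\scn)\simeq\alpha_3$.
\end{lemma}

\begin{proof}
Let $\mf g_c$ be the Lie algebra of the compact form of $G$, and let $\chi\in H^{78}_\sing(BG(\C))$ be its Euler class. We first show that $\chi$ has filtration at least $6$.

In the one-point compactification of $\mf g_c$, let $X_j$ consist of $\infty$ and the orbits of the faces of dimension $\le j$ of the Weyl chamber. Then $X_0=S^0$, and $\chi$ is the pullback of the Thom class along $X_0\to X_6$. The quotient $X_j/X_{j-1}$ is the wedge of the spaces $\Sigma^j(G/P_I)_+$, where $I$ is a set of $j$ simple roots and $P_I$ is the parabolic subgroup obtained by deleting them.

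Consider the complex with terms $\bigoplus_{|I|=j}H_T^*(G/P_I)$, whose differential is the alternating sum of pullbacks. The Schubert class of $w$ occurs in $H_T^*(G/P_I)$ exactly when $I$ contains the descent set of $w$. So the complex is exact except at $j=6$. It follows that $\tilde H^*_T(X_j)$ is concentrated in degrees $\equiv j\pmod 2$.

Each inclusion $X_{j-1}\to X_j$ therefore induces zero on $\tilde H_T^*$. It then induces zero on the descent spectral sequences of these spaces, whose first pages are obtained from $\tilde H^*_T$ by tensoring with $R^\bullet_\Z$. So each of the six inclusions raises filtration. Let $\zeta\in P\cap\mc H^6_{36}$ represent $\chi$.

Now pull back to $G_\scn$. Let $w\in W$ be a Coxeter element of the subsystem $A_2+A_2+A_2$, so that $1+w+w^2=0$. Put $E=\langle w\rangle$ and $A=(1-w)Y_\scn/3Y_\scn$. Then $w$ fixes $A$. If a root $\alpha$ vanished on $A$, then $(1-w^{-1})\alpha/3$ would be a weight of squared length $2/3$, whereas non-zero weights have squared length at least $4/3$. So $\Phi_A=\emptyset$, and $(A,E)$ is a pair.

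Decompose $\mf g_c$ into the Cartan algebra, on which $w$ has no non-zero fixed vector, and its orthogonal complement. With $\eta$ a generator of $H^2(E)$, this gives
\[
\rho_{A,E}(\zeta)=\pm\,\eta^3\prod_{\alpha>0}\alpha|_A\ne0 .
\]

Choose $x\in A_k^\circ$, and let $C$ be the closure of $E$ in the stabilizer of $\lambda x$. Then $C_0$ has order $3$, so it equals $K(G_\scn)=\Spec k[x_4]/(x_4^3)$. By Lemma \ref{special}, $H^6(C,k[\lambda])$ is graded and free of rank one, and its generator reduces to $(x_4^*b)^3$, which has weight $36$. The image of $\zeta$ in this module is non-zero and has weight $36$. So it is a generator, and $\zeta$ restricts to a non-zero multiple of $(x_4^*b)^3$ on $C_0$.
\end{proof}

\begin{prop}\label{finite}
The ring $\mc H$ is a finite module over a finitely generated subalgebra of $P$.
\end{prop}

\begin{proof}
It is enough to show that a point $\xi\in\mc V(\mc H\otimes k)$ at which all elements of $P$ of positive degree vanish is the origin. The Chern classes of a faithful representation give elements of $P\cap\mc H^0$ over which $S$ is finite. So $\xi\in\mc V(K(G))$, by Theorem \ref{strat}. By \eqref{isog}, $K(G)$ embeds in the product of the groups $K(G_i)$ for the simple adjoint quotients $G_i$ of $G$. As \eqref{ss} is natural, we may assume that $G$ is simple and adjoint.

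All classes in $\Ch^1(G)$ are suspensions, because $H^3(BG(\C);\Z)\simeq H^2(G(\C);\Z)$. By \S\ref{chow}, so are the generators of $\Ch(G)$ for $F_4$, $E_7$ and $E_8$, since $\iota$ is a suspension. The $p$-th power $z^p=P^iz$ of a suspension $z\in\Ch^i(G)$ is again one.

So, except for $E_6$ at $p=3$, the group $K(G)$ is a product of groups $\alpha_{p^d}$, and all primitive elements of $\Ch(G)$ are suspensions. The classes $z^*b$ then generate $H^*(K(G),k)$ modulo nilpotents, and $\xi=0$ by Lemma \ref{susp}.

For $E_6$ at $p=3$, Theorem \ref{suslin} and \S\ref{exc} show that $\xi$ comes from the Frobenius kernel $\alpha_3^2$. By Lemma \ref{susp}, $x_1^*b$ vanishes at $\xi$. So $\xi$ comes from $\{x_1=0\}=K(G_\scn)$, and $\xi=0$ by Lemma \ref{euler}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
The boundaries on the successive pages of \eqref{ss} form an increasing chain of $P$-submodules of $\mc H$. By Proposition \ref{finite} the chain stabilizes, so only finitely many differentials are non-zero. By the Leibniz rule there is an $N$ such that $\zeta^{p^N}\in P$ for every homogeneous $\zeta\in\mc H$. So $P\subset\mc H$ is an $F$-isomorphism. By Lemma \ref{bound}, so is $P\to\gr H^*_\sing(BG(\C))$.

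Passing to the associated graded ring does not change the Hilbert series, so Quillen's theorem gives the Krull dimension. The isomorphism with de Rham cohomology is Proposition \ref{dr}.
\end{proof}

\section{Applications to representation theory}\label{sec:app}

Recall that $\mc H^s_i=H^s(G,\Sym^i\mf g^\vee)$.

\begin{cor}
Let $G$ be a connected reductive group over $k$.
\begin{enumerate}
\item The restriction map $H^*(G,\Sym\mf g^\vee)\to H^*(W,\Sym\mf t^\vee)$ has nilpotent kernel.
\item Put $d=\max_A(\rk A+\rk_p\pi(A))$. There is a constant $c>0$ such that
\[
\sum_{s+2i\le n}\dim H^s(G,\Sym^i\mf g^\vee)\sim c\,n^d\qquad(n\to\infty).
\]
If $p$ is odd, then $d=\rk_pG(\C)$.
\end{enumerate}
\end{cor}

\begin{proof}
The target in (1) is the Hodge cohomology of the classifying stack of the normalizer of $T$. This normalizer contains all the subgroups $\mu_A\times E$ used in the proof of Theorem \ref{main}(1). Part (2) follows from finite generation and Theorems \ref{main}(2) and \ref{odd}.
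\end{proof}

\begin{example}[Projective linear groups]
For every $n\geq 2$ and every $p$, the spectrum of $H^*_\Hdg(B\mr{PGL}_n/k)$ has exactly one irreducible component for each power $p^s$ dividing $n$, of dimension
\[
2s+n/p^s-1,
\]
except that for $p=2$ the value of $s$ with $n=2^{s+1}$ is omitted.

Indeed, here $Y/p=\F_p^n/\F_p(1,\dots,1)$. An element of $W_A\subset S_n$ which fixes a letter lies in $W(\Phi_A)$. So in any pair $(A,E)$ the group $E$ acts freely on the $n$ letters, and it is determined up to conjugacy by its rank $s$. Call it $E_s$. Then $(A,E_s)\le(A_s,E_s)$, where $A_s=(Y/p)^{E_s}$ has rank $s+n/p^s-1$. This rank strictly decreases from $s$ to $s+1$, unless $p=2$ and $n=2^{s+1}$, in which case $A_s=A_{s+1}$.

For $p=2$ and $n=4m+2\ge6$ we find two components, of dimensions $4m+1$ and $2m+2$. This agrees with the presentation of Kubrak and Scavia \cite{KS}, in which the second component is the spectrum of $\F_2[x_2,x_3,b_2,\dots,b_{2m+1}]$.
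\end{example}

\begin{example}[The prime $2$]\label{two}
Let $p=2$ and let $r$ be the rank of $G$. Suppose that $-1\in W$ and that no root is divisible by $2$ in the character lattice. Then $(Y/2,\{\pm1\})$ is a pair, so $H^*_\dR(BG/\F_2)$ has Krull dimension at least $r+1$.

On the other hand, $\rk_2G(\C)=r$ for $\mr{Spin}_n$ with $n\ge11$ and $n\equiv3,4,5\pmod 8$ \cite{Q2}, and for the simply connected group $E_7$ \cite{Gri}. For these groups the two sides of Totaro's inequality have different orders of growth, and the conclusion of Theorem \ref{odd} fails. For $\mr{Spin}_{11}$ the two Krull dimensions, $6$ and $5$, can also be read off from the presentations in \cite{Pri}.
\end{example}

\appendix

\section{De Rham cohomology}\label{app}

The following statement is a multiplicative form of Petrov's degeneration theorem \cite[Theorem 5.1]{Pet}.

\begin{prop}\label{dr}
Over $k$ or $\F_p$ there is an isomorphism of graded algebras $H^*_\Hdg(BG)\simeq H^*_\dR(BG)$ which splits the Hodge filtration.
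\end{prop}

\begin{proof}
Let $Z^i\subset\Omega^i$ be the sheaf of closed forms. There are morphisms of sheaves of differential graded algebras
\[
\bigoplus_i\Omega^i[-i]\longleftarrow\bigoplus_iZ^i[-i]\longrightarrow\Omega^\bullet_\dR .
\]
By descent, it is enough to show that both induce isomorphisms on the cohomology of each $\mc Y_n$. By \eqref{pure}, the cohomology of $\Omega^{\ge i}$ maps isomorphically onto $H^{\ge2i}_\dR(\mc Y_n)$. By \eqref{pure} and the Cartier isomorphism, the cohomology of $\tau^{\le i}\Omega^\bullet_\dR$ maps isomorphically onto $H^{\le2i}_\dR(\mc Y_n)$. Now use the exact sequence
\[
0\to Z^i[-i]\to\Omega^{\ge i}\oplus\tau^{\le i}\Omega^\bullet_\dR\to\Omega^\bullet_\dR\to0 .
\]
It shows that $Z^i[-i]$ has cohomology only in degree $2i$, and that this group maps isomorphically to $H^{2i}_\dR(\mc Y_n)$ and to $H^{2i}(\mc Y_n,\Omega^{\geq i})=H^i(\mc Y_n,\Omega^i)$.
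\end{proof}

This gives Theorem \ref{main}(2) for de Rham cohomology. For part (1), let $\zeta$ be a non-nilpotent de Rham class. Decompose it by weight using Proposition \ref{dr}, and discard the nilpotent components. Then its leading term for the Hodge filtration is not nilpotent. By the Hodge case, this term is not nilpotent on some subgroup $\mu_p^a\times(\Z/p)^b$. The Hodge-de Rham spectral sequence of the classifying stack of this subgroup degenerates, by \cite[Proposition 10.1]{Tot} and the K\"unneth formula. So the restriction of $\zeta$ is not nilpotent either.

\end{document}
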